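\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cH}{{\cal H}}
\newcommand{\mg}{{\mathfrak g}}
\newcommand{\ms}{{\mathfrak s}}
\newcommand{\ml}{{\mathfrak l}}
\newcommand{\mpp}{{\mathfrak p}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\bul}{{\bullet}}
\newcommand{\h}{{\hbar}}
\newcommand{\la}{{\lambda}}
\newcommand{\si}{{\sigma}}
\newcommand{\vf}{{\varphi}}
\newcommand{\vt}{{\vartheta}}
\newcommand{\pa}{{\partial}}
\newcommand{\Xo}{X^{\circ}}
\newcommand{\Yo}{Y^{\circ}}

\newtheorem{defi}{Definition}
\newtheorem{pred}{Proposition}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{center}
{\Large\bf Derived Invariance of Poisson Structures\\[0.15cm]
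and Poisson Cohomology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that smooth complex projective varieties with equivalent derived
categories carry the same Poisson structures. There is a linear isomorphism
between their spaces of bivector fields which preserves the Jacobi identity
and the generic rank, and corresponding Poisson structures have
quasi-isomorphic DG Lie algebras of Poisson cochains. No assumption is made
on the dimension or on the canonical class. The proof combines the global
formality theorems for Hochschild cochains and chains with the
Hodge--Riemann relations.
\end{abstract}
~\\
MSC-class: 14F08; 53D17; 16E40.

\section{Introduction}

Kontsevich's formality theorem \cite{K} links Poisson structures on a smooth
variety $X$ to noncommutative deformations of the derived category $D^b(X)$.
This raises the question of whether the Poisson structures are determined by
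the category. An equivalence $D^b(X)\simeq D^b(Y)$ does preserve the second
Hochschild cohomology
\begin{equation}
\label{HH2}
HH^2(X)\cong H^2(X,\cO_X)\oplus H^1(X,T_X)\oplus H^0(X,\wedge^2T_X)\,,
\end{equation}
and it extends to the corresponding first order deformations \cite{Toda}.
However, it mixes the three summands. For example, the Poincar\'e bundle
turns a Poisson structure on an abelian variety into a gerbe on the dual
variety \cite{BBP}.

In this paper we show that the answer is nevertheless positive for all
smooth complex projective varieties. If $X$ and $Y$ are derived equivalent,
we construct a linear isomorphism
$$
\vt\,:\,H^0(X,\wedge^2T_X)\to H^0(Y,\wedge^2T_Y)
$$
which identifies the Poisson structures on $X$ with those on $Y$ and
preserves their generic rank. Moreover, for every Poisson structure $\pi$
the differential graded Lie algebras (DGLAs) of Poisson cochains of
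$(X,\pi)$ and $(Y,\vt\pi)$ are quasi-isomorphic. In particular, the two
Poisson varieties have the same Poisson cohomology.

Let us recall what was known. If the canonical bundle of $X$ is ample or
anti-ample, then $X\cong Y$ by a theorem of Bondal and Orlov \cite{BO}. Popa
and Schnell \cite{PS} proved that the numbers of holomorphic one-forms and
of vector fields are derived invariants. The closest work is the recent
paper \cite{A} of Abuaf, who proved the derived invariance of the number of
holomorphic two-forms and of the existence of a holomorphic symplectic form.
If $c_1(X)=0$, then bivector fields are parallel, automatically Poisson, and
dual to two-forms, so his theorem also counts the Poisson structures in that
case. For a general canonical class bivector fields are not controlled by
Hodge numbers, and the Jacobi identity is a nontrivial condition. As far as
we know, even the derived invariance of the existence of a nonzero Poisson
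structure was open.

The idea of the proof is to regard $X$ and $Y$ as two gradings on a single
$L_\infty$-algebra. This is possible by the global formality theorem
\cite{CVdB}. We move one grading by real powers of ample line bundles until
the two gradings can be made to commute and to single out the same space of
bivector fields. Then we twist by a Poisson structure, using the technique
of \cite{D}, \cite{Dthesis}. The positivity needed to compare the gradings
comes from the action of Hochschild cohomology on Hochschild homology.
Lefschetz operators were combined with this action in \cite{HN} and
\cite{Tae}, and Hodge--Riemann inequalities for traces of Hochschild
operators are used in \cite{A}. We apply such an inequality on the fibers of
a fibration determined by the equivalence.

The paper is arranged in the following way. Section $2$ contains two
statements about graded $L_\infty$-algebras. In section $3$ we review
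Hochschild cohomology, state the main result (theorem \ref{main}), and
recall the formality theorems on which it relies. Section $4$, the longest
one, compares the decompositions (\ref{HH2}) for $X$ and $Y$. In section $5$
we prove theorem \ref{main} and derive its corollaries. The last section
lists some questions which we leave open.

Varieties are complex and irreducible, points are closed points, and
equivalences are exact and $\bbC$-linear. Functors between derived
categories are derived functors. Two DGLAs are called quasi-isomorphic if
they are joined by a chain of $L_\infty$-quasi-isomorphisms.

\section{Weight gradings on $L_\infty$-algebras}

An $L_\infty$-algebra is a graded vector space $M$ with a coderivation $Q$
of degree $1$ and square zero on the coalgebra
$C(M)=\bigoplus_{k\ge1}S^k(M[1])$. An $L_\infty$-morphism $U$ is a morphism
of such DG coalgebras. We write $Q_k$ and $U_k$ for the structure maps, and
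we call $U_1$ the linear part of $U$. The algebra is minimal if $Q_1=0$.

Every DGLA $\mg$ has a minimal model. This is a minimal $L_\infty$-structure
on $H(\mg)$ together with a quasi-isomorphism to $\mg$ inducing the identity
on cohomology. An isomorphism in the homotopy category of DGLAs gives an
$L_\infty$-isomorphism of minimal models, whose linear part is the induced
map on cohomology (see \cite[section 4]{K}).

\begin{defi}
A weight grading on an $L_\infty$-algebra is an additional $\bbZ$-grading,
with finitely many nonzero components, which is preserved by all the
structure maps. Its grading torus is the action $\la$ of $\bbC^*$ in which
$\la(t)$ multiplies the elements of weight $w$ by $t^w$.
\end{defi}
If a DGLA has a weight grading, then homotopy transfer along a
weight-preserving contraction gives a minimal model with a weight grading
and a weight-preserving quasi-isomorphism.

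\subsection{Commuting gradings}

\begin{pred}
\label{tori}
Let $M$ and $M'$ be finite-dimensional minimal $L_\infty$-algebras.
\begin{enumerate}
\item The linear parts of the $L_\infty$-automorphisms of $M$ form a Zariski
closed subgroup of $GL(M)$.

\item Suppose that $M$ and $M'$ have weight gradings with grading tori $\la$
and $\la'$. Let $K:M\to M'$ be an $L_\infty$-isomorphism, and let
$G\subset GL(M)$ be a Zariski closed subgroup containing $\la$ and
$K_1^{-1}\la'K_1$. Then there exist a minimal $L_\infty$-algebra $N$ on the
space $M$, with two weight gradings whose tori commute, and
$L_\infty$-isomorphisms
$$
A:N\to M\,,\qquad A':N\to M'
$$
such that $A$ preserves the first grading, $A'$ preserves the second
grading, $A_1={\rm id}$, and $A'_1\in K_1G$.
\end{enumerate}
\end{pred}
{\bf Proof.} For the first statement we put $G=GL(M)$. Let $G_k$ be the
algebraic group of those automorphisms of the finite-dimensional DG
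coalgebra $\bigoplus_{1\le i\le k}S^i(M[1])$ whose linear part lies in $G$.
The images of the groups $G_l$, $l\ge k$, in $G_k$ form a descending chain
of closed subgroups. The chain stabilizes at a subgroup $\bar G_k$. The maps
$\bar G_{k+1}\to\bar G_k$ are surjective and have unipotent kernels. Their
inverse limit is the group of $L_\infty$-automorphisms of $M$ with linear
part in $G$. The image of this group in $GL(M)$ is therefore $\bar G_1$,
which proves {\it 1}.

Put $\mu=K^{-1}\la'K$. Both $\la$ and $\mu$ define cocharacters of every
$\bar G_k$. We construct compatible elements $a_k\in\bar G_k$ such that
$\la$ commutes with $a_k\mu a_k^{-1}$. For $k=1$ we use the conjugacy of
maximal tori. Suppose that $a_k$ is given, and let $T\subset\bar G_k$ be the
torus generated by $\la$ and $a_k\mu a_k^{-1}$. The preimage of $T$ in
$\bar G_{k+1}$ is a connected solvable group. Its maximal tori are conjugate
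under its unipotent radical, which is the kernel of
$\bar G_{k+1}\to\bar G_k$. Hence $a_k$ has a lift $a_{k+1}$ for which $\la$
and $a_{k+1}\mu a_{k+1}^{-1}$ lie in one torus. In the limit we obtain an
automorphism $a$ of $M$, with linear part in $G$, such that $\la$ and
$a\mu a^{-1}$ commute.

Thus $(\bbC^*)^2$ acts on the DG coalgebra $C(M)$, and $C(M)$ is the sum of
the eigenspaces of this action. Choose an equivariant projection, of degree
zero, of $C(M)$ onto the invariant subspace $M[1]$. It determines a
coalgebra automorphism $R$ of $C(M)$ whose linear part is the identity. This
automorphism intertwines the given action with the linear action induced
from $M$. Let $N$ be the $L_\infty$-algebra with the coderivation
$RQR^{-1}$. Then $A=R^{-1}$ and $A'=Ka^{-1}R^{-1}$ have the required
properties. $\Box$

\subsection{Twisting by Maurer--Cartan elements of weight one}

Let $U:N\to\mg$ be a weight-preserving $L_\infty$-morphism to a DGLA. Let
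$\pi\in N^1$ be an element of weight $1$ which satisfies the Maurer--Cartan
equation $\sum_k\frac1{k!}Q_k(\pi,\dots,\pi)=0$. We put
\begin{equation}
\label{twist}
Q^{\pi}_n=\sum_{k\ge0}\frac1{k!}\,Q_{k+n}(\pi,\dots,\pi,\,\cdot\,)\,,\qquad
U^{\pi}_n=\sum_{k\ge0}\frac1{k!}\,U_{k+n}(\pi,\dots,\pi,\,\cdot\,)\,.
\end{equation}
All these sums are finite because the weights are bounded. For a
Maurer--Cartan element $\gamma$ of $\mg$ we denote by $\mg^{\gamma}$ the
DGLA obtained by adding $[\gamma,\,\cdot\,]$ to the differential.

\begin{pred}
\label{twisting}
Suppose that $U$ is a quasi-isomorphism and that the weights of $\mg^1$ are
at most $1$. Then $U_1\pi$ is a Maurer--Cartan element, and formulas
(\ref{twist}) define an $L_\infty$-algebra $N^\pi$ and a quasi-isomorphism
$U^\pi:N^\pi\to\mg^{U_1\pi}$. The same holds over $\bbC[[\h]]$ with $\h\pi$
in place of $\pi$.
\end{pred}
{\bf Proof.} The terms of the Maurer--Cartan equation have different
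weights, so $\h\pi$ is a Maurer--Cartan element as well. The twisting
procedure of \cite[section 2.3]{D} and \cite[chapter 2]{Dthesis} gives an
$L_\infty$-morphism from $N[[\h]]^{\h\pi}$ to $\mg[[\h]]$ twisted by the
Maurer--Cartan element $\sum_{k\ge1}\frac{\h^k}{k!}U_k(\pi,\dots,\pi)$. The
$k$-th term of this sum has degree $1$ and weight $k$. Hence the sum equals
$\h U_1\pi$. All the formulas are polynomial in $\h$, so we may also set
$\h=1$.

In both cases the twisted linear part preserves the finite decreasing
filtration by weights. On the associated graded complexes it induces $U_1$.
Hence it is a quasi-isomorphism. $\Box$

\section{Algebraic structures on Hochschild cohomology}

For a smooth morphism $Z\to S$ of smooth quasi-projective varieties, with
$S$ affine, we put
$$
HT^j(Z/S)=\bigoplus_{p+q=j}H^q(Z,\wedge^pT_{Z/S})\,,\qquad
HH^j(Z/S)=\Ext^j_{Z\times_SZ}(\cO_\Delta,\cO_\Delta)\,.
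$$
We omit $S$ when it is a point. These two spaces are identified by the
Hochschild--Kostant--Rosenberg (HKR) map \cite{Y}. The local-to-global
spectral sequence for $\Ext$ has the edge map
$$
\si\,:\,HH^j(Z/S)\to H^0(Z,\wedge^jT_{Z/S})\,,
$$
which we call the {\it symbol}. On $HT^j(Z/S)$ it is the projection to the
summand with $q=0$.

We use three operations on Hochschild cohomology: restriction to an open
subset, restriction to a fiber of $Z\to S$, and the direct image
$HH^\bul(Z/S)\to HH^\bul(Z)$ under the embedding
$Z\times_SZ\subset Z\times Z$. They commute with the evident operations on
$HT^\bul$ under the HKR maps, and hence with symbols.

Call a kernel $P\in D^b(Z\times_SZ')$ invertible if its support is proper
over $Z$ and over $Z'$ and it has a two-sided inverse of the same kind with
respect to convolution over $S$. Convolution with such a kernel gives
isomorphisms of algebras
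\begin{equation}
\label{PhiHH}
HH^\bul(Z/S)\cong\Ext^\bul(P,P)\cong HH^\bul(Z'/S)\,.
\end{equation}
The three operations commute with convolution, and therefore with
(\ref{PhiHH}). In the case of open subsets of $Z$ and $Z'$ one has to assume
that they have the same preimage in the supports of $P$ and of its inverse.

If $P=\Delta_*L$ for a line bundle $L$, then (\ref{PhiHH}) is compatible
with the local-to-global spectral sequence. It acts as the identity on the
local $\Ext$ sheaves, since $L$ is locally trivial. Thus {\it tensoring by a
line bundle acts unipotently on $HH^\bul(Z/S)$}.

Now let $X$ be smooth and projective. The wedge product and the Schouten
bracket make $HT^\bul(X)$ a Gerstenhaber algebra. As a graded Lie algebra,
$HT^\bul(X)[1]$ is the cohomology of the Dolbeault DGLA
\begin{equation}
\label{gX}
\mg_X=\Big(\bigoplus_{p,q}A^{0,q}(X,\wedge^pT_X),\ \bar\pa\Big)\,,
\end{equation}
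in which the summand $(p,q)$ has degree $p+q-1$. We give this summand the
weight $p-1$. This is a weight grading, and we fix a weight-preserving
minimal model
$$
U^X\,:\,M_X\to\mg_X\,,\qquad M_X=HT^\bul(X)[1]\,.
$$

A Poisson structure on $X$ is a bivector field $\pi\in H^0(X,\wedge^2T_X)$
with $[\pi,\pi]=0$. Its DGLA of Poisson cochains is $\mg_X^\pi$. Its Poisson
cohomology
$$
HP^k(X,\pi)=H^{k-1}(\mg_X^\pi)
$$
is the hypercohomology of the complex $(\wedge^\bul T_X,[\pi,\,\cdot\,])$.
Our main result is

\begin{teo}
\label{main}
Let $X$ and $Y$ be smooth complex projective varieties such that
$D^b(X)\simeq D^b(Y)$. Then there is an isomorphism of Gerstenhaber algebras
$$
\vt\,:\,HT^\bul(X)\to HT^\bul(Y)
$$
with the following properties.
\begin{enumerate}
\item It maps $H^0(X,T_X)$ onto $H^0(Y,T_Y)$, and $H^0(X,\wedge^2T_X)$ onto
$H^0(Y,\wedge^2T_Y)$.

\item A bivector field $\pi$ on $X$ is Poisson if and only if $\vt\pi$ is
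Poisson. The two bivector fields have the same generic rank.

\item For every Poisson structure $\pi$ on $X$ the DGLAs $\mg_X^{\pi}$ and
$\mg_Y^{\vt\pi}$ are quasi-isomorphic. So are $\mg_X[[\h]]^{\h\pi}$ and
$\mg_Y[[\h]]^{\h\vt\pi}$ over $\bbC[[\h]]$.
\end{enumerate}
\end{teo}

We prove this theorem in the next two sections. First we recall the known
results that we need. The first of them is global formality for cochains,
together with Morita invariance.

\begin{teo}
\label{formality}
Let $Z$ be a smooth quasi-projective variety, and let $C(Z)$ be the
Hochschild DGLA of the DG category of perfect complexes on $Z$.
\begin{enumerate}
\item {\rm(Calaque--Van den Bergh)} Let $I_Z:HT^\bul(Z)\to HH^\bul(Z)$ be
contraction with ${\rm td}(Z)^{1/2}$ followed by the HKR map. Then $I_Z$ is
an isomorphism of Gerstenhaber algebras. If $Z$ is projective, it is induced
by an isomorphism $\mg_Z\simeq C(Z)$ in the homotopy category of DGLAs.

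\item {\rm(Keller)} For an invertible kernel on $Z\times Z'$, the map
(\ref{PhiHH}) is induced by an isomorphism $C(Z)\simeq C(Z')$ in the
homotopy category of DGLAs. In particular, it preserves the bracket.
\end{enumerate}
\end{teo}
The first statement is proved in \cite[theorems 1.3 and 1.8]{CVdB} for the
sheaves of polyvector fields and polydifferential operators. The derived
sections of the former are computed by (\ref{gX}). Those of the latter are
identified with $C(Z)$ by \cite[theorem 3.1]{VdB} and
\cite[section 7]{LVdB}. For the second statement see \cite{Kel}, and see
\cite{Toen} for the description of DG functors by kernels. From now on we
identify $HT^\bul(Z)$ with $HH^\bul(Z)$ by means of $I_Z$. This
identification commutes with symbols and with restriction to open subsets.

The second result is a consequence of formality for Hochschild chains
\cite{Sh}, \cite{D}. For a smooth projective variety $F$ we put
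$$
V(F)=H^\bul(F,\bbC)\,,\qquad V_k(F)=\bigoplus_{p-q=k}H^{p,q}(F)\,.
$$
A class $u\in HT^j(F)$ acts by contraction $\iota_u:V_k(F)\to V_{k-j}(F)$.
For $u\in H^j(F,\cO_F)$ this is the cup product. (The passage to the Betti
normalization of Chern classes rescales $\iota_u$ by a nonzero constant on
each summand of $HT^j(F)$. We include this constant in the notation.) If
$c_1(F)=0$ in $H^2(F,\bbR)$, we define a sesquilinear form on $V(F)$ by
\begin{equation}
\label{Mukai}
\langle a,b\rangle=i^{\,m}\int_Fa\cup\bar b\,,\qquad a\in H^m(F,\bbC)\,.
\end{equation}

\begin{teo}
\label{chains}
Let $\Psi:D^b(F)\to D^b(F')$ be an equivalence between smooth projective
varieties. Denote by the same letter the induced map on $HT^\bul$ and the
cohomological Fourier--Mukai transform $V(F)\to V(F')$. Then
$$
\Psi\circ\iota_u=\iota_{\Psi u}\circ\Psi\,,\qquad \Psi(V_k(F))=V_k(F')\,.
$$
If $c_1(F)$ and $c_1(F')$ vanish in real cohomology, then $\Psi$ preserves
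the form (\ref{Mukai}).
\end{teo}
The first formula follows from \cite[theorem 1.4]{CRVdB} and
\cite[theorem 1.2]{MS}. For the rest see \cite[section 5.2]{H}, where it is
shown that $\Psi$ is real, preserves $p-q$, and is an isometry for the Mukai
pairing.

\section{Lefschetz triples and the symbol map}

The purpose of this section is to correct the isomorphism (\ref{PhiHH}) so
that it respects enough of the decomposition (\ref{HH2}).

\subsection{Polarized triples}

Let $E$ be a finite-dimensional complex vector space and let
$\ms\subset\End_\bbC(E)$ be a real Lie subalgebra. Consider elements
$e,h,f\in\ms$ such that $[h,e]=2e$, $[h,f]=-2f$, and $[e,f]=h$. Let
$w=\exp(e)\exp(-f)\exp(e)$ be the Weyl element, and put
$\theta x=wxw^{-1}$.

\begin{defi}
\label{polarized}
The triple $(e,h,f)$ is polarized if
\begin{enumerate}
\item the eigenvalues of $\ad_h$ on $\ms$ belong to $\{-2,0,2\}$, and
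\item there is a positive definite Hermitian form on $E$ for which
$x^*=-\theta x$ for all $x\in\ms$.
\end{enumerate}
\end{defi}
Gradings of this kind are familiar from the Jordan--Lefschetz pairs of
\cite{LL}.

\begin{pred}
\label{triples}
Let $(e,h,f)$ and $(e',h',f')$ be polarized triples in $\ms$, possibly for
different Hermitian forms. If the operator $[e,e']$ is nilpotent, then
$$
[h,e']=2e'\,,\qquad [h',e]=2e\,.
$$
\end{pred}
{\bf Proof.} Let $\ms=\ms_{-2}\oplus\ms_0\oplus\ms_2$ be the eigenspace
decomposition for $\ad_h$, and put $\mpp=\ms_0\oplus\ms_2$. The subspace
$\ms_2$ is an abelian ideal of $\mpp$ and consists of nilpotent operators.
We use primes for the same objects attached to the second triple.

Consider the invariant form $\kappa(x,y)={\rm Re}\,{\rm tr}_E(xy)$. As a
module over the first triple, $\ms$ is a sum of trivial and
three-dimensional representations. Hence, if $x_{-2}$ is the component of
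$x\in\ms$ in $\ms_{-2}$, we have $\ad_e^2x=2\theta x_{-2}$. Therefore
$$
\kappa([e,x],[e,x])=-\kappa(x,\ad_e^2x)=2\,{\rm tr}_E(x_{-2}\,x_{-2}^*)\,.
$$
It follows that
\begin{equation}
\label{test}
[e,x]\ \mbox{is nilpotent}\quad\Longrightarrow\quad x\in\mpp\,,
\end{equation}
and similarly for the second triple.

By (\ref{test}) we have $e'\in\mpp$ and $e\in\mpp'$. Write $e'=y+z$ with
$y\in\ms_0$ and $z\in\ms_2$. The operator $[h,e']=2z$ is nilpotent, so
(\ref{test}) also gives $h\in\mpp'$. Since $\ms_2'$ is an ideal of $\mpp'$
containing $e'$, it contains $z$, $y$, and $[y,e]$. This ideal is abelian,
and so
$$
[y,[y,e]]=0\,.
$$

Write $y=c+s$, where $c$ commutes with the first triple and $s$ lies in the
sum of the three-dimensional representations. Both have $\ad_h$-eigenvalue
zero. Hence $\theta c=c$ and $\theta s=-s$, that is, $c^*=-c$ and $s^*=s$.
Since $e^*=f$, we have $[s,e]^*=[f,s]$. Thus
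$$
0=\kappa(f,[y,[y,e]])=\kappa([f,s],[s,e])
={\rm tr}_E\big([s,e]^*[s,e]\big)\,.
$$
This gives $[s,e]=0$. The operator $\ad_e$ is injective on the middle
eigenspace of a three-dimensional representation, so $s=0$. Now $y=c$ is
skew-Hermitian. It is also nilpotent, because $y\in\ms_2'$. Hence $y=0$ and
$e'\in\ms_2$. The second identity follows by symmetry. $\Box$

\subsection{Varieties with vanishing first Chern class}

Let $F$ be a smooth projective variety of dimension $d$ with $c_1(F)=0$ in
$H^2(F,\bbR)$, and let $\omega$ be an ample class. Let $(e,h,f)$ be the
Lefschetz triple on $V=V(F)$. Thus $e$ is the cup product with $\omega$, and
$h$ acts on $H^m(F,\bbC)$ as $m-d$. The triple preserves each $V_k$. We
record two consequences of Hodge theory.

First, the operators $e$ and $h$ are skew for the form (\ref{Mukai}). So is
$f$, because it is determined by $e$ and $h$. If $a\in H^{p,q}(F)$ is
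primitive, $m=p+q$, and $l=d-m$, then the Weyl element acts by
$$
w\,e^ra=(-1)^r\frac{r!}{(l-r)!}\,e^{l-r}a\,,\qquad 0\le r\le l\,.
$$
Hence
$$
\langle e^ra,w\,e^ra\rangle
=\frac{r!}{(l-r)!}\;i^{\,m}\int_Fa\cup\bar a\cup\omega^l\,.
$$
Put $k=p-q$. By the Hodge--Riemann relations, for $a\ne0$ this number is a
positive multiple of $i^{\,m^2-k}=(-1)^{k(k-1)/2}$. Distinct summands of the
Lefschetz decomposition of $V_k$ are orthogonal for the form
$\langle\,\cdot\,,w\,\cdot\,\rangle$. Therefore
\begin{equation}
\label{metric}
(a,b)=(-1)^{k(k-1)/2}\langle a,wb\rangle
\end{equation}
is a positive definite Hermitian form on $V_k$. Note that $w^2$ is a scalar
on $V_k$. Consequently, if an operator $x$ preserves each $V_k$ and is skew
for (\ref{Mukai}), then its adjoint with respect to (\ref{metric}) is
\begin{equation}
\label{adjoint}
x^*=-wxw^{-1}\,.
\end{equation}

The second consequence is the following statement (compare \cite{HN},
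\cite{Tae}).

\begin{pred}
\label{harmonic}
For each $j$ the space $\{\iota_u:u\in HT^j(F)\}$ is stable under
commutators with $e$, $h$, and $f$. For $u\in HT^j(F)$ the operator
$\ad_e^j(\iota_u)$ is the cup product with a class in $H^j(F,\cO_F)$, and
this class vanishes if and only if $\si(u)=0$.
\end{pred}
{\bf Proof.} For $u\in H^q(F,\wedge^pT_F)$ we have
$[h,\iota_u]=(q-p)\iota_u$. To treat $e$ and $f$ we represent $\omega$ by a
Ricci-flat K\"ahler form \cite{Yau}. The canonical bundle $K_F$ is then a
flat Hermitian line bundle. Let $L$ and $\Lambda$ be the pointwise Lefschetz
operators on differential forms. Commutators with them preserve the span of
contractions with $(1,0)$-vectors and multiplications by $(0,1)$-forms.
Hence there are pointwise operators $L_0$ and $\Lambda_0$ on
$\bigoplus_{p+q=j}A^{0,q}(F,\wedge^pT_F)$ such that
$$
[L,\iota_u]=\iota_{L_0u}\,,\qquad[\Lambda,\iota_u]=\iota_{\Lambda_0u}\,.
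$$

Let $\Omega$ be a local parallel section of $K_F$. The map
$u\mapsto\iota_u\Omega\otimes\Omega^{-1}$ identifies
$A^{0,q}(F,\wedge^pT_F)$ with $A^{d-p,q}(F,K_F^{-1})$, and it identifies the
harmonic elements. Since $L\Omega=\Lambda\Omega=0$, it turns $L_0$ and
$\Lambda_0$ into $L$ and $\Lambda$. We now apply the K\"ahler identities and
the hard Lefschetz theorem with coefficients in the flat bundle $K_F^{-1}$.
They show that $L_0$ and $\Lambda_0$ preserve harmonic elements and that
\begin{equation}
\label{HL}
L_0^j\,:\,H^0(F,\wedge^jT_F)\to H^j(F,\cO_F)
\end{equation}
is an isomorphism.

If $u$ and a form $\alpha$ are harmonic, then the contraction of their
cohomology classes is represented by $\cH(\iota_u\alpha)$, where $\cH$ is
the harmonic projection. The operators $L$ and $\Lambda$ commute with $\cH$.
Hence $[e,\iota_u]=\iota_{L_0u}$ and $[f,\iota_u]=\iota_{\Lambda_0u}$ on
cohomology. Finally, $L_0^j$ kills the summands with $p<j$, so the last
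assertion follows from (\ref{HL}). $\Box$

\begin{pred}
\label{fiber}
Let $F$ and $F'$ be smooth projective varieties with vanishing real first
Chern classes, equipped with ample classes, and let $j\in\{1,2\}$. Suppose
that we are given linear isomorphisms $\Theta:HT^j(F)\to HT^j(F')$ and
$\Theta:V(F)\to V(F')$ such that
\begin{enumerate}
\item $\Theta\circ\iota_u=\iota_{\Theta u}\circ\Theta$ for all
$u\in HT^j(F)$,
\item $\Theta$ preserves the subspaces $V_k$ and the form (\ref{Mukai}),
\item the operator $[e,\Theta^{-1}e'\Theta]$ is nilpotent, where $e$ and
$e'$ are the cup products with the ample classes.
\end{enumerate}
Then $\si(u)=0$ if and only if $\si(\Theta u)=0$.
\end{pred}
{\bf Proof.} We identify $V(F')$ with $V=V(F)$ by means of $\Theta$. Let
$\ml\subset\End(V)$ be the real Lie algebra generated by the two Lefschetz
triples. Its elements preserve each $V_k$ and are skew for (\ref{Mukai}). By
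proposition \ref{harmonic} and condition {\it 1}, the algebra $\ml$
normalizes the space of operators $\iota_u$, $u\in HT^j(F)$. Hence it acts
by commutators on
$$
E=\{\iota_u|_{V_0}\,:\,u\in HT^j(F)\}\subset\Hom(V_0,V_{-j})\,.
$$
Let $\ms$ be the image of $\ml$ in $\End(E)$. We claim that the images of
both triples are polarized. By symmetry it suffices to consider the first
one.

Equip $E$ with the Hilbert--Schmidt metric defined by (\ref{metric}). The
adjoint of $\ad_x$ is $\ad_{x^*}$. Thus (\ref{adjoint}) gives the second
condition of definition \ref{polarized}.

The eigenvalues of $h$ on $E$ belong to $\{-j,2-j,\dots,j\}$. For $j=1$ this
already gives the first condition. Let $j=2$. The eigenvalues of $\ad_h$ on
$\ms$ are symmetric about zero. So we have to show that an element $x\in\ml$
with $[h,x]=-4x$ acts trivially on $E$. It can act nontrivially only on the
operators $\iota_\beta$ with $\beta\in H^2(F,\cO_F)$, and for these
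$$
[x,\iota_\beta]=\iota_\gamma\,,\qquad\gamma\in H^0(F,\wedge^2T_F)\,.
$$
Let $r\ge0$ be the largest integer with $\beta^r\ne0$. The operators
$\iota_\beta$ and $\iota_\gamma$ commute, so
\begin{equation}
\label{rank}
0=[x,\iota_\beta^{\,r+1}]=(r+1)\,\iota_\beta^{\,r}\,\iota_\gamma\,.
\end{equation}
By Bochner's theorem $\gamma$ is parallel for the Ricci-flat metric. If
$\gamma\ne0$, then its Hermitian dual is a parallel, hence holomorphic,
two-form $\eta$, and $\iota_\gamma\eta$ is a nonzero constant. Applying
(\ref{rank}) to $\eta$ we get $\beta^r=0$, which is a contradiction. Thus
$\gamma=0$, and the claim is proved.

By condition {\it 3} the commutator of $e$ and $e'$ acts nilpotently on $E$.
Proposition \ref{triples} shows that $e'$ raises the eigenvalues of $h$ on
$E$ by $2$. The kernel of $e^j$ on $E$ is the sum of the eigenspaces of $h$
with eigenvalues greater than $-j$. It is therefore contained in the kernel
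of $(e')^j$. By symmetry the two kernels coincide. Both units
$1\in H^0(F,\bbC)$ and $1\in H^0(F',\bbC)$ lie in $V_0$. So, by proposition
\ref{harmonic}, $\iota_u|_{V_0}$ lies in the first kernel exactly when
$\si(u)=0$, and in the second kernel exactly when $\si(\Theta u)=0$. $\Box$

\subsection{The fibration determined by an equivalence}

For the rest of the paper $X$ and $Y$ are as in theorem \ref{main}. By
Orlov's theorem the equivalence $\Phi:D^b(X)\to D^b(Y)$ is given by an
invertible kernel $P$. Let $Z\subset X\times Y$ be its support. We use the
following standard facts \cite{Kaw}, \cite[sections 5.1 and 6.1]{H}. The
inverse kernel has the same support. The projections of $Z$ to $X$ and $Y$
are surjective and have connected fibers. The pull-backs of $K_X$ and $K_Y$
have the same degree on every curve in $Z$.

We also use the quotient theorem of Campana and Koll\'ar \cite{Cam},
\cite[theorem IV.4.16]{Kol} in the following form. {\it Let $X$ be normal
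and projective. Let $R\subset X\times X$ be a closed symmetric subset which
contains the diagonal and has connected fibers $R(x)$ over $X$. Then there
are a dense open subset $\Xo\subset X$ and a proper surjective morphism
$\Xo\to B$, each fiber of which is a class of the equivalence relation on
$X$ generated by $R$.}

The next statement is a version, for this quotient, of the results of Toda
\cite{Toda1} and of Lieblich and Olsson \cite{LO} on canonical fibrations.

\begin{pred}
\label{fibration}
There are dense open subsets $\Xo\subset X$ and $\Yo\subset Y$ with the same
preimage in $Z$, a smooth affine variety $B$, and smooth projective
morphisms with connected fibers
$$
\rho:\Xo\to B\,,\qquad\rho':\Yo\to B
$$
such that
\begin{enumerate}
\item the fibers of $\rho$ and $\rho'$ have vanishing real first Chern
class,
\item $P|_{\Xo\times\Yo}$ is the direct image of an invertible kernel
$\widetilde P$ on $\Xo\times_B\Yo$,
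\item the bundle $\Omega^1_B$ has a basis $d\vf_1,\dots,d\vf_r$ with
$\vf_k\in\cO(B)$.
\end{enumerate}
\end{pred}
{\bf Proof.} Let $R$ be the image of $Z\times_YZ$ in $X\times X$. The set
$R(x)$ is a union of fibers of $Z\to Y$ passing through $x$, so it is
connected. Let $\rho:\Xo\to B$ be the quotient. Its fibers are connected.

For a subset $T\subset X$ let $Z(T)\subset Y$ be the image of
$Z\cap(T\times Y)$. Since $\Xo$ is a union of equivalence classes, the set
$\Yo=Z(\Xo)$ is the complement of the closed set $Z(X\setminus\Xo)$. The
open sets $\Xo$ and $\Yo$ have the same preimage $Z^\circ$ in $Z$. The map
$Z^\circ\to B$ is constant on the fibers of $Z^\circ\to\Yo$. So the reduced
image of $Z^\circ$ in $B\times\Yo$ is proper and bijective over the smooth
variety $\Yo$. By Zariski's main theorem it is the graph of a morphism
$\rho'$. This morphism is proper and has connected fibers, because the same
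is true of $Z^\circ\to B$ and $Z^\circ\to\Yo$ is surjective. After shrinking
$B$ we may assume that $B$ is smooth and affine, that $\rho$ and $\rho'$ are
smooth, and that {\it 3} holds.

Suppose that $K_X$ has degree zero on all curves in a closed set
$T\subset X$. Every curve in $Z(T)$ is dominated by a curve in
$Z\cap(T\times Y)$. Hence $K_Y$ has degree zero on all curves in $Z(T)$. The
same holds with $X$ and $Y$ interchanged. By induction $K_X$ has degree zero
on all curves in the closed sets $R(x)$, $R(R(x))$, and so on. An
irreducible curve in the equivalence class of $x$ lies in one of these
countably many sets. Thus $K_X$ is numerically trivial on each fiber $F$ of
$\rho$, and $K_Y$ is numerically trivial on the fiber $Z(F)$ of $\rho'$. The
adjunction formula gives {\it 1}.

The kernel $P^\circ=P|_{\Xo\times\Yo}$ is invertible. By (\ref{PhiHH}),
$$
\Ext^{<0}(P^\circ,P^\circ)=0\,,\qquad
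\Hom(P^\circ,P^\circ)=\cO(\Xo)=\cO(B)\,.
$$
For $\vf\in\cO(B)$ the function $\rho^*\vf-\rho'^*\vf$ vanishes on
$Z^\circ$, so it acts nilpotently on $P^\circ$. The ring $\cO(B)$ is
reduced, so this action is zero. Thus the ring $A=\cO(B\times B)$ maps to
$\Hom(P^\circ,P^\circ)$ by restriction to the diagonal.

Let $J$ be an injective resolution of $P^\circ$, and put
${\cal E}=\tau_{\le0}\End(J)$. This is a DG algebra over $A$, and
${\cal E}\to\cO(B)$ is a quasi-isomorphism. The variety $\Xo\times\Yo$ is
flat over $A$. Hence
$$
\cO_{\Xo\times\Yo}\otimes_A{\cal E}\ \longrightarrow\
\cO_{\Xo\times\Yo}\otimes_A\cO(B)=\cO_{\Xo\times_B\Yo}
$$
is a quasi-isomorphism of sheaves of DG algebras. Restriction of scalars
along it is an equivalence of derived categories. The complex $J$ is a
module over the left-hand side. So $P^\circ$ is the direct image of a
complex $\widetilde P$ on $\Xo\times_B\Yo$, which has bounded coherent
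cohomology.

The inverse kernel descends in the same way. The two convolutions of the
descended kernels over $B$ become $\cO_\Delta$ after the direct image under
a closed embedding. They are therefore isomorphic to $\cO_\Delta$. This
proves {\it 2}. $\Box$

\subsection{Correction by real powers of line bundles}

For $u\in HT^2(X)$ and $1\le k\le r$ we put
$$
\pa_ku=[\,\rho^*\vf_k,\,u|_{\Xo}]\in HT^1(\Xo)\,.
$$
Up to sign, $\pa_k$ is contraction with $\rho^*d\vf_k$ on each summand. We
define a flag $0=W_0\subset W_1\subset W_2\subset W_3\subset W_4=HT^2(X)$ by
\begin{equation}
\label{flag}
\begin{array}{l}
W_1=\{u\,:\,\pa_ku=0\ \mbox{for all }k,\ \mbox{and}\ \si(u)=0\}\,,\\[0.15cm]
W_2=\{u\,:\,\pa_ku=0\ \mbox{for all }k\}\,,\\[0.15cm]
W_3=\{u\,:\,\si(\pa_ku)=0\ \mbox{for all }k\}\,.
\end{array}
\end{equation}
These subspaces are graded by the weight. All elements of weight at most $0$
lie in $W_3$. A bivector field which lies in $W_3$ lies in $W_2$. Hence
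\begin{equation}
\label{weights}
\begin{array}{l}
\mbox{the weights of $W_1/W_0$ and $W_3/W_2$ are at most $0$,}\\[0.1cm]
\mbox{the weights of $W_2/W_1$ and $W_4/W_3$ are equal to $1$.}
\end{array}
\end{equation}
We write $W_i(X)$ for these subspaces. The subspaces $W_i(Y)$ are defined in
the same way, using the functions $\rho'^*\vf_k$.

\begin{pred}
\label{correction}
There is an $L_\infty$-isomorphism $M_X\to M_Y$ whose linear part
$\Theta:HT^\bul(X)\to HT^\bul(Y)$ is an isomorphism of Gerstenhaber algebras
and satisfies
$$
\Theta\big(H^1(X,\cO_X)\big)=H^1(Y,\cO_Y)\,,\qquad
\Theta\big(W_i(X)\big)=W_i(Y)\quad(i=1,2,3)\,.
$$
\end{pred}
{\bf Proof.} Denote the fibers over $b\in B$ by $F_b$ and $F'_b$. The
kernels $P$, $P^\circ$, $\widetilde P$, and
$\widetilde P|_{F_b\times F'_b}$ identify each of the spaces
\begin{equation}
\label{spaces}
HH^\bul(X)\to HH^\bul(\Xo)\leftarrow HH^\bul(\Xo/B)\to HH^\bul(F_b)\,,
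\qquad V(F_b)
\end{equation}
with its counterpart for $Y$. We denote all these isomorphisms by $\Phi$.
They commute with the arrows in (\ref{spaces}).

Fix ample line bundles $L_X$ on $X$ and $L_Y$ on $Y$. On each of the spaces
(\ref{spaces}) we have the unipotent operators
$$
T_1=(L_X\otimes\,\cdot\,)\,,\qquad
T_2=\Phi^{-1}\circ(L_Y\otimes\,\cdot\,)\circ\Phi\,.
$$
Their powers $T_i^t=\exp(t\log T_i)$ are polynomial in $t$. So a word
$$
g=T_{i_1}^{t_1}\cdots T_{i_s}^{t_s}\,,\qquad t_1,\dots,t_s\in\bbR\,,
$$
acts on all these spaces at once. We put $\Theta=\Phi\circ g^{-1}$.

For integer exponents $\Theta$ is induced by an invertible kernel which
descends to $\Xo\times_B\Yo$. In that case it commutes with the arrows in
(\ref{spaces}), and it sends $\rho^*\vf_k\in HH^0(\Xo)$ to $\rho'^*\vf_k$.
By theorem \ref{formality} it preserves the Gerstenhaber structures on
$HH^\bul(X)$ and $HH^\bul(\Xo)$. By theorem \ref{chains} it satisfies
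conditions {\it 1} and {\it 2} of proposition \ref{fiber} on every fiber.
These properties are polynomial identities in the exponents. Hence they hold
for all real exponents.

By theorem \ref{formality} the operators $T_1$ and $T_2$ on $HT^\bul(X)$ are
linear parts of automorphisms of $M_X$. By the first part of proposition
\ref{tori} so are their real powers. Therefore, for every word $g$, the map
$\Theta$ is the linear part of an $L_\infty$-isomorphism $M_X\to M_Y$.

We now choose $g$. Fix a point $b\in B$, and let $e$ and $e'$ be the cup
products with $c_1(L_X)$ on $F_b$ and with $c_1(L_Y)$ on $F'_b$. On
$H^\bul(F_b,\bbR)$ we have $\log T_1=e$ and $\log T_2=\Phi^{-1}e'\Phi$. The
words $g$ act on this space through a connected linear Lie group. Being
generated by unipotent one-parameter subgroups, it is the identity component
of a real algebraic group. By a theorem of Mostow and Vinberg \cite{Mos},
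\cite{Vin}, its maximal connected subgroups which are triangular over $\bbR$
are conjugate. Hence there is a word $g$ such that $e$ and
$$
g\,\Phi^{-1}e'\Phi\,g^{-1}=\Theta^{-1}e'\Theta
$$
are triangular in the same basis. Their commutator is then nilpotent.

The maps $e$, $e'$, and $\Phi$ on the cohomology of the fibers are defined
by restrictions of cohomology classes on $\Xo$, $\Yo$, and
$\Xo\times_B\Yo$. They are therefore morphisms of local systems on $B$.
Since $B$ is connected, the commutator is nilpotent for every $b$. Thus
proposition \ref{fiber} applies to all fibers. A relative polyvector field
vanishes if it vanishes on all fibers, so we obtain
\begin{equation}
\label{key}
\si(u)=0\ \Longleftrightarrow\ \si(\Theta u)=0\,,
\qquad u\in HH^j(\Xo/B)\,,\quad j=1,2\,.
\end{equation}

Call a class in $HH^j(\Xo)$ vertical if it comes from $HH^j(\Xo/B)$. Since
$\wedge^jT_{\Xo/B}$ is a subbundle of $\wedge^jT_{\Xo}$, the equivalence
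(\ref{key}) also holds for vertical classes. The image of
$HT^j(\Xo/B)\to HT^j(\Xo)$ is stable under contraction with
${\rm td}(\Xo)^{1/2}$. Hence, under our identification $I_{\Xo}$, it
consists of vertical classes. The same is true for $\Yo$.

The kernel of $\si$ on $HT^1(\Xo)$ is $H^1(\Xo,\cO)$, which consists of
vertical classes. By (\ref{key}), applied in both directions, $\Theta$ maps
this kernel onto the kernel of $\si$ on $HT^1(\Yo)$. A vector field vanishes
if it vanishes on a dense open subset. It follows that $\Theta$ maps
$H^1(X,\cO_X)$ onto $H^1(Y,\cO_Y)$. Since $\Theta$ commutes with the
operators $\pa_k$, it also follows that $\Theta(W_i(X))=W_i(Y)$ for $i=2,3$.

Finally, let $u=\beta+\xi+\gamma\in W_2(X)$ be decomposed as in (\ref{HH2}).
Consider the exact sequence
$$
0\to T_{\Xo/B}\to T_{\Xo}\to\cO_{\Xo}^{\,r}\to0
$$
given by the forms $\rho^*d\vf_k$. The equations $\pa_k\xi=0$ say that
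$\xi|_{\Xo}$ comes from $H^1(\Xo,T_{\Xo/B})$. The equations
$\pa_k\gamma=0$ say that $\gamma|_{\Xo}$ is a section of
$\wedge^2T_{\Xo/B}$. Hence $u|_{\Xo}$ is vertical. By (\ref{key}), $u$ lies
in $W_1(X)$ if and only if $\Theta u$ lies in $W_1(Y)$. $\Box$

\section{Derived invariance of Poisson structures and its applications}

\subsection{Proof of theorem \ref{main}}

Let $K:M_X\to M_Y$ be the isomorphism of proposition \ref{correction}, so
that $K_1=\Theta$. Let $\la$ and $\la'$ be the grading tori of $M_X$ and
$M_Y$. They preserve the wedge product up to a scalar:
\begin{equation}
\label{scalar}
\la(t)(u\wedge v)=t\,\la(t)u\wedge\la(t)v\,,
\end{equation}
and similarly for $\la'$. Let $G$ be the group of degree-preserving linear
automorphisms of $HT^\bul(X)$ which preserve the subspaces $H^1(X,\cO_X)$
and $W_i(X)$, and which preserve the wedge product up to a nonzero scalar.
This is a Zariski closed subgroup. It contains $\la$, and by proposition
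\ref{correction} it contains $\Theta^{-1}\la'\Theta$.

Proposition \ref{tori} now gives a minimal $L_\infty$-algebra $N$ with two
commuting weight gradings and quasi-isomorphisms
\begin{equation}
\label{diagram}
\mg_X\ \stackrel{U^X}{\longleftarrow}\ M_X\ \stackrel{A}{\longleftarrow}\
N\ \stackrel{A'}{\longrightarrow}\ M_Y\
\stackrel{U^Y}{\longrightarrow}\ \mg_Y\,.
\end{equation}
The two left arrows preserve the first grading, and the two right arrows
preserve the second one. Moreover, $A_1={\rm id}$ and $A_1'\in\Theta G$.

We put $\vt=A'_1$. This map preserves the bracket, because it is the linear
part of the isomorphism $A'A^{-1}$ of minimal models. It preserves the wedge
product up to a scalar. By (\ref{scalar}) we can make this scalar equal to
$1$ by replacing $A'$ with $\la'(t)A'$ for a suitable $t$. Thus $\vt$ is an
isomorphism of Gerstenhaber algebras. It maps $H^1(X,\cO_X)$ onto
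$H^1(Y,\cO_Y)$ and $W_i(X)$ onto $W_i(Y)$.

The space $N^1=HT^2(X)$ is a direct sum of subspaces $N^1_{a,a'}$, where $a$
and $a'$ are the two weights. The second grading is the pull-back under
$\vt$ of the weight grading of $HT^2(Y)$. Hence the flag $W_\bul(X)$ is
graded for both gradings, and (\ref{weights}) holds for both. If
$N^1_{a,a'}\ne0$, then the pair $(a,a')$ occurs in one of the quotients
$W_i/W_{i-1}$. So either $a=a'=1$, or both $a$ and $a'$ are at most $0$.
Therefore
\begin{equation}
\label{top}
H^0(X,\wedge^2T_X)=N^1_{1,1}=\vt^{-1}\big(H^0(Y,\wedge^2T_Y)\big)\,.
\end{equation}
The same argument applies to $N^0=HT^1(X)$. Both weights equal $-1$ on the
subspace $H^1(X,\cO_X)$, and both equal $0$ on the quotient by it. Hence
$\vt$ maps $H^0(X,T_X)$ onto $H^0(Y,T_Y)$. This proves statement {\it 1}.

A bivector field $\pi$ is Poisson when $[\pi,\pi]=0$ in $HT^3(X)$. Its
generic rank is at least $2k$ exactly when $\pi^{\wedge k}\ne0$ in
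$HT^{2k}(X)$. Both conditions are preserved by an isomorphism of
Gerstenhaber algebras. This proves statement {\it 2}.

Let $\pi$ be a Poisson structure on $X$, regarded as an element of $N^1$. By
(\ref{top}) it has weight $1$ for both gradings. The element
$Q_k(\pi,\dots,\pi)\in N^2$ has first weight $k$. The first weights of
$N^2=HT^3(X)$ are at most $2$, so this element vanishes for $k\ge3$. It also
vanishes for $k=1$ and $k=2$, since $N$ is minimal and $[\pi,\pi]=0$. Thus
$\pi$ is a Maurer--Cartan element of $N$.

The weights of $\mg_X^1$ and $\mg_Y^1$ are at most $1$. We apply proposition
\ref{twisting} to $U^X\circ A$ with the first grading, and to $U^Y\circ A'$
with the second grading. The algebra $N^\pi$ does not depend on the choice
of the grading. We obtain quasi-isomorphisms
$$
\mg_X^{\pi}\ \longleftarrow\ N^\pi\ \longrightarrow\ \mg_Y^{\vt\pi}\,,
$$
as well as their versions over $\bbC[[\h]]$. This proves statement {\it 3}
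and completes the proof of the theorem. $\Box$

\subsection{Applications of theorem \ref{main}}

The Poisson structures on $X$ form the subscheme of $H^0(X,\wedge^2T_X)$
defined by the quadratic equations $[\pi,\pi]=0$. Two Poisson structures are
called compatible if their Schouten bracket vanishes. A Poisson structure
$\pi$ is called exact if $\pi=[v,\pi]$ for a vector field $v$. These notions
involve only brackets of vector and bivector fields. So the first two
statements of the theorem give

\begin{cor}
Derived equivalent smooth complex projective varieties have linearly
isomorphic schemes of Poisson structures. The isomorphism preserves the
generic rank, compatibility, and exactness. In particular, the existence of
a nonzero Poisson structure, the existence of a generically symplectic one,
and the largest dimension of a linear space of Poisson structures are
derived invariants. $\Box$
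\end{cor}

Quasi-isomorphic DGLAs have isomorphic cohomology and isomorphic deformation
functors \cite[section 4]{K}. Hence the third statement gives

\begin{cor}
For every Poisson structure $\pi$ on $X$ there is an isomorphism of graded
Lie algebras
$$
HP^\bul(X,\pi)[1]\cong HP^\bul(Y,\vt\pi)[1]\,.
$$
The Maurer--Cartan deformation functors of $\mg_X^\pi$ and $\mg_Y^{\vt\pi}$
are isomorphic. $\Box$
\end{cor}

Our last application concerns quantization. Choose an
$L_\infty$-quasi-isomorphism $\mg_X\to C(X)$ representing the isomorphism of
theorem \ref{formality}. It sends $\h\pi$ to a Maurer--Cartan element $\Pi$
of $C(X)[[\h]]$, the deformation quantization of $\pi$. By the Hochschild
DGLA of the quantization we mean the twisted DGLA $C(X)[[\h]]^{\Pi}$.

\begin{cor}
The Hochschild DGLAs of the quantizations of $(X,\pi)$ and $(Y,\vt\pi)$ are
quasi-isomorphic over $\bbC[[\h]]$.
\end{cor}
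{\bf Proof.} A quasi-isomorphism remains a quasi-isomorphism after twisting
by a Maurer--Cartan element divisible by $\h$ \cite[section 2.3]{D}. So the
two Hochschild DGLAs are quasi-isomorphic to $\mg_X[[\h]]^{\h\pi}$ and to
$\mg_Y[[\h]]^{\h\vt\pi}$. It remains to apply statement {\it 3} of theorem
\ref{main}. $\Box$

\section{Concluding remarks}

The isomorphism $\vt$ is not canonical. It depends on the ample line
bundles, on the word $g$, and on the choices made in proposition \ref{tori}.
We do not claim that it is induced by an equivalence. Accordingly, we do not
claim that the quantized categories themselves are equivalent.

The restriction to vector and bivector fields comes from proposition
\ref{fiber}. There, identity (\ref{rank}) shows that $\ad_h$ has only three
eigenvalues on $\ms$. The identity has no counterpart for a class in
$H^3(F,\cO_F)$, whose square is zero. We do not know whether the dimension
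of $H^0(X,\wedge^3T_X)$ is a derived invariant. For varieties with $c_1=0$
this is the question about $h^{0,3}$ raised in \cite{A}.

Two further questions remain. Our comparison of Poisson cohomology uses only
the Lie structure, and it would be interesting to make it compatible with
the wedge product. It would also be interesting to know how the degeneracy
loci and the symplectic foliations of $\pi$ and $\vt\pi$ are related.

\end{document}
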